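\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathpazo}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}


\begin{document}
\title{Irreducible lattices in products acting on the line}
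\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a superrigidity theorem for actions by homeomorphisms on the line. Let $\Gamma$ be a cocompact lattice with dense projections in a product of compactly generated locally compact groups. A minimal action of $\Gamma$ is either an action by translations or, after dividing by its centralizer, the restriction of a continuous action of one factor. No linearity, no smoothness and no Property (T) are assumed.

It follows that $\Gamma$ has a non-trivial left-orderable quotient exactly when one of the factors acts non-trivially on the line. In particular, the lattices of Burger and Mozes in products of trees are not left-orderable and all their actions on the circle are finite. No infinite simple group acting geometrically on a CAT(0) cube complex acts non-trivially on the circle.
\end{abstract}

\section{Introduction}

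The topological side of the Zimmer program asks how much of the rigidity of higher rank lattices survives when they act on manifolds by mere homeomorphisms. It is best understood in dimension one. Witte showed that finite index subgroups of $\SL_n(\Z)$, $n\geq3$, act on the circle only through finite groups \cite{Wit94}. Ghys then found a finite orbit for every action on the circle of a lattice in a simple Lie group of higher rank \cite{Ghy99}. A finite orbit reduces the problem to actions on the line, that is, to a question of left-orderability. This last step took twenty more years. It was completed by Deroin and Hurtado for irreducible lattices in semisimple Lie groups \cite{DH20}, and Morris adapted their method to $p$-adic groups \cite{Mor24}.

One would like to know which features of these lattices are responsible. Property (T) is enough for actions of class $C^{1+\alpha}$, $\alpha>1/2$, by a theorem of Navas \cite{Nav02}. For homeomorphisms it is not enough, at least among topological groups: Duchesne constructed a closed subgroup of $\Homeo^+(\bS^1)$ with Property (T) and without invariant probability measure \cite{Duc20}.

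A second source of rigidity, independent of Property (T), is irreducibility in a product. Shalom discovered that superrigidity for isometric actions on Hilbert spaces holds in products of \emph{arbitrary} compactly generated locally compact groups \cite{Sha00}. In this generality, actions on the circle were studied by Navas for diffeomorphisms \cite{Nav05}, and by Bader, Furman and Shaker \cite{BFS06} and Burger \cite{Bur11} for homeomorphisms. The last two works are the counterpart of Ghys' theorem, and they say nothing about actions with a finite orbit. To our knowledge, there was no counterpart of the theorem of Deroin and Hurtado outside the world of algebraic groups. We prove one here, for the following class of groups.

\begin{definition}
Let $G=G_1\times\dots\times G_n$, where $n\geq2$ and each $G_i$ is a compactly generated, second countable, locally compact group. A discrete cocompact subgroup $\Gamma<G$ is an \emph{irreducible cocompact lattice} if its projection to each $G_i$ is dense.
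\end{definition}

Such a group $\Gamma$ is finitely generated. The density condition can always be arranged, by replacing each $G_i$ with the closure of the projection of $\Gamma$.

In what follows, $X$ is the line $\R$ or the circle $\bS^1=\R/\Z$. Rotations of the circle are also called translations. Actions on $X$ are by orientation-preserving homeomorphisms, and the \emph{centralizer} of an action is the centralizer of its image in $\Homeo^+(X)$.

\begin{theorem}\label{main}
Let $\Gamma<G$ be an irreducible cocompact lattice and let $\rho$ be a minimal action of $\Gamma$ on $X$, with centralizer $Z$. Then one of the following holds.
\begin{enumerate}
\item The action $\rho$ is conjugate to an action by translations.
\item The group $Z$ is cyclic, possibly trivial, and the action of $\Gamma$ on $X/Z$ extends to a continuous action of $G$ in which all factors but one act trivially.
\end{enumerate}
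\end{theorem}

For the circle, this is contained in \cite{BFS06,Bur11}, and we obtain a new proof. The new case is the line. It shows that the existence of an action depends only on the ambient group.

\begin{theorem}\label{order}
An irreducible cocompact lattice $\Gamma<G$ has a non-trivial left-orderable quotient if and only if some factor $G_i$ has a non-trivial continuous action on the line.

Moreover, if $G$ has no non-trivial continuous homomorphism to $\R$, then every action of $\Gamma$ on the line without global fixed point is semiconjugate to an action that extends continuously to $G$ and factors through one $G_i$.
\end{theorem}

Returning to the circle, we can now pass from finite orbits to finite images.

\begin{theorem}\label{circle}
Let $\Gamma<G$ be an irreducible cocompact lattice. Assume that no open subgroup of finite index of a factor $G_i$ has an infinite discrete quotient, a non-trivial continuous homomorphism to $\R$, or a continuous homomorphism onto $\PSL_2(\R)$. Then every action on the circle of a finite index subgroup of $\Gamma$ has finite image.
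\end{theorem}

The main non-linear examples are lattices in products of trees. A group acting on a tree is \emph{locally primitive} if each vertex stabilizer acts primitively on the edges at that vertex.

\begin{corollary}\label{trees}
Let $T_1,\dots,T_n$ be locally finite trees, $n\geq2$, and let $\Gamma<\Aut(T_1)\times\dots\times\Aut(T_n)$ be a discrete subgroup acting cocompactly on $T_1\times\dots\times T_n$.
\begin{enumerate}
\item The group $\Gamma$ has a non-trivial left-orderable quotient if and only if it maps onto $\Z$.
\item If each projection of $\Gamma$ is non-discrete and locally primitive, then every action of $\Gamma$ on the circle has finite image and no finite index subgroup of $\Gamma$ is left-orderable.
\end{enumerate}
\end{corollary}

The second point applies to the virtually simple lattices of Burger and Mozes \cite{BM00}. For simple groups, no local hypothesis is needed.

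\begin{corollary}\label{simple}
Let $\Gamma$ be an infinite finitely generated simple group. Assume that $\Gamma$ is a cocompact lattice in a product of two non-compact second countable locally compact groups, or that it acts properly and cocompactly on a CAT(0) cube complex. Then every action of $\Gamma$ on the line or on the circle is trivial.
\end{corollary}

There is also a superrigidity statement for commensurators.

\begin{corollary}\label{comm}
Let $\Lambda$ be a cocompact lattice in a compactly generated, second countable, locally compact group $H$. Let $\Gamma$ be a finitely generated dense subgroup of $H$ that contains and commensurates $\Lambda$. If a minimal action of $\Gamma$ on the line has trivial centralizer and is non-trivial on $\Lambda$, then it extends continuously to $H$.
\end{corollary}

\begin{remark}
The groups in Corollary~\ref{trees} act properly on products of trees, so they have the Haagerup property. Their rigidity in dimension one thus owes nothing to Property (T). Our results say nothing about Kazhdan groups in general. They also leave out non-uniform lattices, which are covered by \cite{DH20} in the Lie case.
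\end{remark}

\begin{remark}
One cannot avoid dividing by $Z$ in Theorem~\ref{main}. The quotient by the center and the abelianization embed the braid group $B_3$ in $\PSL_2(\Z)\times\Z$, with index $6$ and surjective projections. As the preimage of $\PSL_2(\Z)$ in $\widetilde{\PSL}_2(\R)$, it acts faithfully and minimally on the line. This action does not extend to the product, because $\PSL_2(\Z)$ is generated by torsion elements.
\end{remark}

\begin{remark}
Here is the idea of the proof. We attach to the action a family $(\nu_g)_{g\in G}$ of Radon measures on $X$ that is equivariant and harmonic in each variable. On the line, these measures are infinite, but the differences $\nu_{bg}-\nu_g$ have bounded primitives. For $b$ in one factor, such a primitive gives a bounded harmonic function for the random walk of another factor. That walk is recurrent, so $\nu_g$ is a sum of functions of one variable. Positivity then leaves room for one summand only.

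Stationary measures on the suspension of the action are the framework of \cite{DH20}. The recurrence statement (Lemma~\ref{recurrence}) and the area function in Proposition~\ref{bounded} are adapted from Deroin, Kleptsyn, Navas and Parwani \cite{DKNP13}, who treat random walks on a finitely generated group. The use of extreme rays goes back to Choquet and Deny \cite{CD60}. The splitting in Proposition~\ref{splitting} is a non-linear analogue of the splitting of cocycles in \cite{Sha00}.
\end{remark}

\noindent\textbf{Organization of the note.} Section~\ref{background} collects facts on minimal actions and proves the recurrence of random walks on the suspension. In Section~\ref{fields} we construct the family $(\nu_g)$ and show that it depends on a single variable. The three theorems are proved in Section~\ref{extension} and the corollaries in Section~\ref{examples}.

\section{Minimal actions and suspensions}\label{background}

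\subsection{Minimal actions}
We use the following classical facts, for which we refer to \cite{Ghy01,DNR14}. A countable group is left-orderable if and only if it acts faithfully on the line. If a finitely generated group acts on the line without global fixed point, then either it maps onto $\Z$ or the action is semiconjugate to a minimal one. An action on the circle without finite orbit is semiconjugate to a minimal one. The group $\Homeo^+(X)$ carries the compact-open topology, for which it is Polish. A compact group can only act trivially on the line, and it acts on the circle by rotations up to conjugation.

\begin{lemma}\label{centralizer}
Let $\rho$ be a minimal action on $X$ that is not conjugate to an action by translations. Then its centralizer $Z$ is cyclic and acts freely and properly. The induced action on $X/Z$ is minimal and has trivial centralizer.
\end{lemma}

\begin{proof}
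The fixed set of an element of $Z$ is closed and $\rho$-invariant, so $Z$ acts freely. By H\"older's theorem, $Z$ is semiconjugate to an isomorphic group of translations. Suppose that this group is dense. Then $Z$ has a unique minimal set, which is $\rho$-invariant and hence equal to $X$. So $Z$ is conjugate to a dense group of translations, and only translations commute with such a group. This is excluded. Thus $Z$ is cyclic and acts properly.

Assume $Z\neq1$. An element of the centralizer of the action on the circle $X/Z$ lifts to $X$. The lift conjugates each $\rho(\gamma)$ to $\rho(\gamma)z$ for some $z\in Z$. Comparing translation numbers (rotation numbers if $X=\bS^1$) gives $z=1$. So the lift belongs to $Z$.
\end{proof}

\begin{lemma}\label{lie}
Let $H$ be a locally compact group with a continuous minimal action on $X$ whose centralizer is trivial. If the kernel is not open, then up to conjugation either $X=\R$ and the image is a non-abelian group of affine maps, or $X=\bS^1$ and the image is $\PSL_2(\R)$.
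\end{lemma}

\begin{proof}
We may assume that the action is faithful and that $H$ is not discrete. By the description of compact groups recalled above, some neighborhood of the identity contains no non-trivial compact subgroup. So $H$ is a Lie group \cite{MZ55}. Its identity component $H^0$ is non-trivial and normal. It therefore has no fixed point, and it is transitive. By Lie's classification \cite[\S4.1]{Ghy01}, $H^0$ is conjugate to the group of translations, the affine group or $\widetilde{\PSL}_2(\R)$ if $X=\R$, and to $\SO(2)$ or a finite cover of $\PSL_2(\R)$ if $X=\bS^1$.

The group $\SO(2)$ and the center of a cover of $\PSL_2(\R)$ are centralized by their normalizers in $\Homeo^+(X)$. This rules out $\SO(2)$ and the non-trivial covers. Finally, the normalizer of the translations of $\R$ is the affine group, and $\PSL_2(\R)$ is its own normalizer in $\Homeo^+(\bS^1)$.
\end{proof}

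\subsection{The suspension}
Until the end of Section~\ref{fields}, we fix an irreducible cocompact lattice $\Gamma<G$ and a minimal action $\rho$ of $\Gamma$ on $X$. Since it has a lattice, $G$ is unimodular. We equip $Y=G/\Gamma$ with its invariant probability measure.

The \emph{suspension} $E$ is the quotient of $G\times X$ by the action $(g,t)\gamma=(g\gamma,\rho(\gamma)^{-1}t)$. It is a bundle over $Y$ with fiber $X$. The group $G$ acts on $E$ by left multiplication, and this action is minimal because $\rho$ is. A function on $E$ is a function on $G\times X$ such that $u(g\gamma,t)=u(g,\rho(\gamma)t)$. Radon measures on $E$ correspond to $\Gamma$-invariant Radon measures on $G\times X$.

On each $G_i$, choose a symmetric probability measure $\mu_i$ with a continuous compactly supported density, positive on an open generating neighborhood of the identity. Let $\mu$ be the product of the $\mu_i$ and let $k$ be its density. On any $G$-space, we consider the operators
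\[
P_iu(z)=\int_{G_i}u(az)\,d\mu_i(a),\qquad P=P_1\cdots P_n .
\]
They commute with each other, and they act on measures by duality. We start with a Harnack inequality. Put $\varepsilon(b)=\sup_a|k(ab^{-1})-k(a)|$. This function is bounded and tends to $0$ as $b\to1$.

\begin{lemma}\label{harnack}
For each compact set $K\subset G$, there are $r\geq1$ and $C>0$ such that the following hold for all $b\in K$ and $g\in G$.
\begin{enumerate}
\item If $u\colon G\to[0,\infty]$ is measurable and $Pu=u$, then $u(bg)\leq(1+C\varepsilon(b))\,u(g)$.
\item If $u\colon G\to\R$ is continuous and $d=Pu-u$ is bounded, then
\[
|u(bg)-u(g)|\leq C\int|u(ag)-u(g)|\,d\mu^{*r}(a)+2\|d\|_\infty .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $r$ large, the continuous function $k^{*r}$ is positive on the compact set $(\supp k)(K\cup\{1\})$. Hence $|k(ab^{-1})-k(a)|\leq C\varepsilon(b)\,k^{*r}(a)$ for all $a\in G$ and $b\in K$. Both points follow from the formula $Pu(bg)=\int u(ag)k(ab^{-1})\,da$. For the second one, apply it to $u-u(g)$.
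\end{proof}

\subsection{Recurrence}
Fix a factor $G_i$ and let $a_1,a_2,\dots$ be independent with law $\mu_i$. The \emph{trajectory} of $z\in E$ is the sequence $z_j=a_j\cdots a_1z$. We do not assume that $G_i$ is ergodic on $Y$.

\begin{lemma}\label{recurrence}
For almost every $y\in Y$ and almost every sequence $(a_j)$, the trajectory of every point above $y$ visits some compact subset of $E$ infinitely often.
\end{lemma}

\begin{proof}
If $X=\bS^1$, then $E$ is compact. So assume $X=\R$. A relatively compact Borel fundamental domain for $\Gamma$ identifies $E$ with $Y\times\R$ in such a way that
\[
a(y,t)=\bigl(ay,\rho(\alpha(a,y))t\bigr),
\]
where $\alpha\colon G\times Y\to\Gamma$ is a cocycle taking finitely many values on $\supp\mu_i\times Y$. A trajectory $(y_j,t_j)$ that leaves every compact set thus satisfies $t_j\to+\infty$ or $t_j\to-\infty$. The two cases are symmetric, so we rule out the first one.

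Let $A$ be the set of pairs $(y,(a_j))$ such that $t_j\to+\infty$ for some starting point $t$, equivalently for all large $t$. Let $q(y)$ be the probability of $A$ given $y$. The set $A$ is invariant under the shift, so $P_iq=q$. Since the measure on $Y$ is invariant,
\[
\iint\bigl(q(ay)-q(y)\bigr)^2\,d\mu_i(a)\,dy=2\|q\|_2^2-2\langle P_iq,q\rangle=0 .
\]
So $q(y_j)=q(y)$ almost surely. By L\'evy's zero-one law, $q(y_j)$ tends to the indicator function of $A$. Hence $q$ is almost everywhere the indicator function of a set $Y'$, which is invariant up to null sets.

Suppose that $Y'$ has positive measure, and choose $y$ uniformly in $Y'$. For $R$ large, the trajectory of $(y,R)$ tends to $+\infty$ with probability greater than $1/2$. So for $j$ large, the random element $\gamma=\alpha(a_j\cdots a_1,y)$ satisfies $\rho(\gamma)R>R$ with probability greater than $1/2$. But the involution $(s,y)\mapsto(s^{-1},sy)$ preserves the law of $(a_j\cdots a_1,y)$ and changes $\gamma$ into $\gamma^{-1}$. Thus the disjoint events $\rho(\gamma)R>R$ and $\rho(\gamma)R<R$ have the same probability. This is a contradiction.
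\end{proof}

\begin{lemma}\label{conservative}
Let $m\neq0$ be a Radon measure on $E$ that gives no mass to preimages of null subsets of $Y$, and assume that $P_im=cm$. Then $c\geq1$.

Assume moreover that $c=1$, and let $u\colon E\to[0,\infty)$ be measurable with $P_iu=u$ $m$-almost everywhere. Then $u(az)=u(z)$ for $\mu_i\otimes m$-almost every $(a,z)$.
\end{lemma}

\begin{proof}
Let $M=m\otimes\mu_i^{\N}$. If $c<1$, then $\sum_jP_i^jm(K)<\infty$ for every compact set $K$. So $M$-almost every trajectory visits each compact set finitely often, which contradicts Lemma~\ref{recurrence}.

If $c=1$, the shift $S(z,a_1,a_2,\dots)=(a_1z,a_2,\dots)$ preserves $M$. Let $W$ be a measurable set whose preimages $S^{-j}W$ are pairwise disjoint, and let $\widehat K=K\times G_i^{\N}$ with $K\subset E$ compact. For every $N$,
\[
\sum_{j=0}^NM\bigl(W\cap S^{-j}\widehat K\bigr)=\sum_{j=0}^NM\bigl(S^{-(N-j)}W\cap S^{-N}\widehat K\bigr)\leq m(K).
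\]
So almost every point of $W$ visits each compact set finitely often, and $W$ is null by Lemma~\ref{recurrence}. Thus $S$ is conservative: almost every point of a measurable set returns to it infinitely often.

For $m$-almost every $z$, the sequence $u(z_j)$ is a non-negative martingale, so it converges almost surely. Let $p<p'$ be rational. A trajectory that returns infinitely often to the set $\{u(z_0)<p,\ u(z_1)>p'\}$ gives a divergent sequence $u(z_j)$. So this set is null, and the same holds with $z_0$ and $z_1$ exchanged.
\end{proof}

\section{Construction of a harmonic field and consequences}\label{fields}

\subsection{Construction of the field}

\begin{definition}
A \emph{harmonic field} is a family $\nu=(\nu_g)_{g\in G}$ of Radon measures on $X$ such that, for every relatively compact Borel set $A\subset X$,
\begin{itemize}
\item the function $g\mapsto\nu_g(A)$ is continuous and fixed by each $P_i$,
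\item $\nu_{g\gamma}(A)=\nu_g(\rho(\gamma)A)$ for all $g\in G$ and $\gamma\in\Gamma$.
\end{itemize}
It is \emph{extremal} if it is non-zero and every harmonic field $\eta\leq\nu$ is a constant multiple of $\nu$.
\end{definition}

A harmonic field defines the $\Gamma$-invariant measure $dg\,d\nu_g(t)$ on $G\times X$. The corresponding measure on $E$ is fixed by each $P_i$, and Lemma~\ref{conservative} applies to it.

\begin{proposition}\label{existence}
There is an extremal harmonic field.
\end{proposition}

\begin{proof}
Let $Q=\frac1n\sum_iP_i$, and let $\mathcal C$ be the cone of Radon measures $m$ on $E$ with $Qm=m$. Fix a non-zero function $\varphi\geq0$ in $C_c(E)$. As $G$ acts minimally on $E$, every point satisfies $Q^l\varphi>0$ for some $l$. So every function in $C_c(E)$ is dominated by a finite combination of the $Q^l\varphi$. It follows that the set of Radon measures with $Qm\leq2m$ and $m(\varphi)=1$ is vaguely compact, and that $m(\varphi)>0$ for every non-zero $m\in\mathcal C$.

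Let us check that $\mathcal C\neq\{0\}$. If $X=\bS^1$, this is the existence of a stationary measure on a compact space. If $X=\R$, let $(w_j)_{j\geq2}$ be a sequence that leaves every compact subset of $E$, and put
\[
m_j=\lambda_j\sum_{l\geq0}(1-1/j)^l\,Q^l\delta_{w_j},
\]
where $\lambda_j$ is chosen so that $m_j(\varphi)=1$. Then $(1-1/j)Qm_j=m_j-\lambda_j\delta_{w_j}$. In particular $Qm_j\leq2m_j$, and every vague limit point of $(m_j)$ is a non-zero element of $\mathcal C$.

By the Krein--Milman theorem, some $m\neq0$ spans an extreme ray of $\mathcal C$. Each $P_im$ lies in $\mathcal C$, and $m=\frac1n\sum_iP_im$. So $P_im=c_im$, with $c_i>0$ and $\sum_ic_i=n$. Let $c=c_1\cdots c_n$ and let $\widetilde m$ be the lift of $m$ to $G\times X$. The equality $Pm=cm$ says that $\widetilde m=dg\,d\nu_g(t)$, where
\[
\nu_g(A)=c^{-1}\int_{G\times A}k(gh^{-1})\,d\widetilde m(h,t).
\]
This family is continuous in $g$, and $\nu_{g\gamma}(A)=\nu_g(\rho(\gamma)A)$ by $\Gamma$-invariance of $\widetilde m$. Lemma~\ref{conservative} now applies to $m$ and gives $c_i\geq1$ for all $i$. Hence $c_i=1$ for all $i$. Since $\mu_i$ is symmetric, this means that $g\mapsto\nu_g(A)$ is fixed by $P_i$. So $\nu$ is a harmonic field. It is extremal because $m$ spans an extreme ray.
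\end{proof}

From now on, $\nu$ is an extremal harmonic field and $m$ is the associated measure on $E$. By Lemma~\ref{harnack}, for each compact set $K\subset G$ there is $L\geq1$ such that
\begin{equation}\label{comparable}
L^{-1}\nu_g\leq\nu_{bg}\leq L\,\nu_g\qquad(b\in K,\ g\in G).
\end{equation}

\begin{lemma}\label{atoms}
Each $\nu_g$ has full support and no atoms. If $X=\R$, it gives infinite mass to every half-line. If $X=\bS^1$, its total mass does not depend on $g$.
\end{lemma}

\begin{proof}
By \eqref{comparable}, the measures $\nu_g$ have a common support. It is non-empty and $\rho$-invariant, so it is $X$.

The function $u(g,t)=\nu_g(\{t\})$ is defined on $E$ and fixed by each $P_i$. Suppose that $t$ is an atom of some $\nu_g$, hence of all of them. Lemma~\ref{conservative} gives $u(ag,t)=u(g,t)$ for almost all $a\in\supp\mu_i$ and $g\in G$, and then for all of them by continuity. So $u(g,t)$ does not depend on $g$. In particular $\nu_1(\{\rho(\gamma)t\})=\nu_1(\{t\})$ for all $\gamma$. The orbit of $t$ is then locally finite, which contradicts minimality.

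Let $X=\R$ and suppose that $u(g,t)=\nu_g((-\infty,t])$ is finite at some point. By Lemma~\ref{harnack}, it is finite and continuous everywhere. By Lemma~\ref{conservative} and the fullness of the supports, it does not depend on $g$. Thus $u(1,\rho(\gamma)t)=u(1,t)$ for all $\gamma$ and $t$. As $u(1,\cdot)$ is strictly increasing, $\rho$ is trivial, which is absurd. Right half-lines are treated in the same way.

If $X=\bS^1$, the total mass is a continuous function on $Y$ fixed by $P$. It is constant by the maximum principle.
\end{proof}

When $X=\bS^1$, we normalize $\nu$ so that each $\nu_g$ is a probability measure.

\subsection{Bounded displacement}
In this subsection $X=\R$. For $t'<t$, we let $\nu_g[t,t']$ stand for $-\nu_g[t',t]$. Choose $\chi\geq0$ in $C_c(G)$ with $\sum_\gamma\chi(g\gamma)=1$ for all $g$, and define
\[
F(g,t)=F_g(t)=\sum_{\gamma\in\Gamma}\chi(g\gamma)\,\nu_g[\rho(\gamma)0,t].
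\]
The function $F$ is continuous and satisfies
\begin{equation}\label{primitive}
F_{g\gamma}=F_g\circ\rho(\gamma),\qquad F_g(t')-F_g(t)=\nu_g[t,t'].
\end{equation}
By Lemma~\ref{atoms}, each $F_g$ is a homeomorphism of $\R$. Since $\nu$ is harmonic, $P^rF-F$ does not depend on $t$. So it is a continuous function $d_r$ on the compact space $Y$.

\begin{proposition}\label{bounded}
For every compact set $K\subset G$, the quantity $|F(hg,t)-F(g,t)|$ is bounded over all $h\in K$, $g\in G$ and $t\in\R$.
\end{proposition}

\begin{proof}
The homeomorphism $f_{h,g}=F_{hg}\circ F_g^{-1}$ depends only on $h$ and $g\Gamma$. We have to bound $|f_{h,g}(x)-x|$ for $h\in K$, and we may assume $1\in K$. Choose a compact set $K_1$ such that $K_1g\Gamma=G$ for every $g\in G$. Let $r$ and $C$ be given by Lemma~\ref{harnack} for the compact set $KK_1$. By \eqref{comparable}, there is $L$ such that $f_{h,g}$ is $L$-bi-Lipschitz whenever $h\in K\cup\supp\mu^{*r}$.

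Let $f=f_{h,g}$ be random, where $h$ has law $\mu^{*r}$ and $g\Gamma$ is uniform in $Y$ and independent of $h$. Since $f_{h,g}^{-1}=f_{h^{-1},hg}$, the maps $f$ and $f^{-1}$ have the same law. Moreover $\mathbf E f(x)=x+\delta$ for all $x$, where $\delta=\int_Yd_r$. Consider the area
\[
\Phi_f(x)=\int_{f^{-1}(x)}^x\bigl(f(s)-x\bigr)\,ds .
\]
It is non-negative, and its derivative is $f(x)+f^{-1}(x)-2x$. So $\mathbf E\Phi_f$ is a non-negative function on the whole line with constant derivative $2\delta$. It is therefore a constant $B$. As $f$ is $L$-Lipschitz, $\Phi_f(x)\geq(f(x)-x)^2/2L$. We conclude that
\[
\mathbf E|f(x)-x|\leq\sqrt{2LB}\qquad\text{for all }x\in\R .
\]

Fix $x\in\R$. By the last inequality, there is $g_0\in G$ such that the point $t=F_{g_0}^{-1}(x)$ satisfies
\[
\int|F(ag_0,t)-F(g_0,t)|\,d\mu^{*r}(a)\leq\sqrt{2LB}.
\]
Lemma~\ref{harnack} applied to $F(\cdot,t)$ gives $|F(bg_0,t)-x|\leq C_1$ for all $b\in KK_1$, where the constant $C_1=C\sqrt{2LB}+2\|d_1\|_\infty$ does not depend on $x$.

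Now let $h\in K$ and $g\in G$. Write $g\Gamma=bg_0\Gamma$ with $b\in K_1$. The map $f_{h,g}$ sends $F(bg_0,t)$ to $F(hbg_0,t)$, and both numbers are within $C_1$ of $x$. Since $f_{h,g}$ is $L$-Lipschitz, $|f_{h,g}(x)-x|\leq(L+1)C_1$.
\end{proof}

\subsection{Splitting of the field}
Again $X$ is the line or the circle.

\begin{proposition}\label{splitting}
Let $a\in G_i$ and $b\in G_l$ with $i\neq l$. Then for all $g\in G$,
\[
\nu_{abg}-\nu_{ag}=\nu_{bg}-\nu_g .
\]
\end{proposition}

\begin{proof}
Fix $b$. There is a bounded Borel function $D$ on $E$ such that $D(g,\cdot)$ is a primitive of $\nu_{bg}-\nu_g$ for every $g$. If $X=\R$, take $D(g,t)=F(bg,t)-F(g,t)$, which is bounded by Proposition~\ref{bounded}. If $X=\bS^1$, the measure $\nu_{bg}-\nu_g$ has total mass zero, and we take its primitive with zero mean for $\nu_g$.

The element $b$ commutes with $G_i$ and $\nu$ is fixed by $P_i$. Hence $e=P_iD-D$ does not depend on $t$: it is a function on $Y$. So are the functions
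\[
v_N=\frac1N\sum_{j<N}\bigl(P_i^jD-D\bigr).
\]
They are bounded by $2\|D\|_\infty$, and
\[
e+P_iv_N-v_N=\frac1N\bigl(P_i^ND-D\bigr)
\]
tends to $0$ uniformly. Let $v$ be a weak limit point of $(v_N)$ in $L^2(Y)$. Then $v$ is bounded and $e+P_iv-v=0$ almost everywhere. In other words, the bounded function $D+v$ on $E$ is fixed by $P_i$ $m$-almost everywhere.

By Lemma~\ref{conservative}, applied after adding a constant, $(D+v)(az)=(D+v)(z)$ for $\mu_i\otimes m$-almost every $(a,z)$. We subtract the values at two points of the same fiber, which removes $v$. For almost every $(a,g)$ and $\nu_g\otimes\nu_g$-almost every $(t,t')$, we get
\[
(\nu_{bag}-\nu_{ag})[t,t']=(\nu_{bg}-\nu_g)[t,t'] .
\]
By Lemma~\ref{atoms} and continuity, this holds for all $a\in\supp\mu_i$ and all $g,t,t'$. Finally, $\supp\mu_i$ generates $G_i$.
\end{proof}

\begin{proposition}\label{onevariable}
There is an index $i$ such that $\nu_g$ depends only on the coordinate $g_i$.
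\end{proposition}

\begin{proof}
Fix $i$ and write $G=G_i\times G'$. Proposition~\ref{splitting} gives
\begin{equation}\label{sum}
\nu_{(h,g')}=\nu_{(h,1)}+\bigl(\nu_{(1,g')}-\nu_1\bigr)\qquad(h\in G_i,\ g'\in G').
\end{equation}
Let $\eta_g=\inf_{a\in G_i}\nu_{ag}$, the infimum being taken in the lattice of Radon measures on $X$. This family is $\Gamma$-equivariant and satisfies $0\leq\eta\leq\nu$. By \eqref{sum},
\[
\eta_{(h,g')}=\eta_1+\nu_{(1,g')}-\nu_1 .
\]
So $\eta$ is continuous, independent of $h$, and fixed by $P_l$ for $l\neq i$. Hence it is a harmonic field, and $\eta=\theta\nu$ for some $\theta\geq0$ by extremality.

If $\theta=0$, then $\nu_{(1,g')}=\nu_1$ for all $g'$, and $\nu_g$ depends only on $g_i$ by \eqref{sum}. If $\theta>0$, then $\nu_g$ does not depend on $g_i$. If this second case occurs for every $i$, then $\nu$ is constant and any index will do.
\end{proof}

\section{Extension of the action}\label{extension}

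\begin{proposition}\label{extend}
Let $\Gamma<G$ be an irreducible cocompact lattice and let $\rho$ be a minimal action of $\Gamma$ on $X$ with trivial centralizer. Then $\rho$ extends to a continuous action of $G$ that factors through one $G_i$.
\end{proposition}

\begin{proof}
Let $\nu$ be an extremal harmonic field. By Proposition~\ref{onevariable}, we may assume that $\nu_g$ depends only on $g_1$, and we write $\nu_h$ for $h\in G_1$. By Lemma~\ref{atoms}, we may conjugate the action so that the measure $\nu_1$ attached to the identity is the Lebesgue measure. Put $\phi_h(t)=\nu_h[0,t]$. The map $h\mapsto\phi_h$ is continuous from $G_1$ to $\Homeo^+(X)$, and $\phi_1=\Id$. Let $T_s$ be the translation by $s$. The equivariance of $\nu$ reads
\begin{equation}\label{form}
\rho(\gamma)=T_{\rho(\gamma)0}\circ\phi_{\gamma_1}\qquad(\gamma\in\Gamma).
\end{equation}
If $X=\R$, then \eqref{primitive} and Proposition~\ref{bounded} show that $|\phi_h(t)-t|$ is bounded, uniformly for $h$ in a compact set. In particular each $\rho(\gamma)$ has bounded displacement.

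Let $H$ be the closure of $\{(\gamma_1,\rho(\gamma)):\gamma\in\Gamma\}$ in $G_1\times\Homeo^+(X)$. By \eqref{form}, it lies in the closed set $\{(h,T_s\phi_h)\}$, which is homeomorphic to $G_1\times X$. So $H$ is a locally compact group.

We claim that the projection $H\to G_1$ is injective. Its kernel is a closed group of translations normalized by $\rho(\Gamma)$. If it consists of all translations, then each $\rho(\gamma)$ is a rotation or an affine map of bounded displacement. So $\rho$ is an action by translations, whose centralizer is not trivial. Hence the kernel is discrete, and thus cyclic. It is then centralized by $\rho(\Gamma)$, so it is trivial.

Let $(\gamma^{(j)})$ be a sequence in $\Gamma$ with $\gamma^{(j)}_1\to1$. We show that $\rho(\gamma^{(j)})\to\Id$. Put $s_j=\rho(\gamma^{(j)})0$. By \eqref{form}, for each limit point $s$ of $(s_j)$ in $X$, the pair $(1,T_s)$ belongs to $H$. So $s=0$ by the claim. This settles the case where $(s_j)$ is bounded, in particular the case of the circle.

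Suppose now that $X=\R$ and, after extracting, that $|s_j|\to\infty$. Fix $\sigma\in\Gamma$ and let $\kappa_j=\gamma^{(j)}\sigma(\gamma^{(j)})^{-1}\sigma^{-1}$. The first coordinate of $\kappa_j$ tends to $1$. With $\psi_j=\phi_{\gamma^{(j)}_1}$, we have
\[
\rho(\kappa_j)=T_{s_j}\,\psi_j\,\rho(\sigma)\,\psi_j^{-1}\,T_{-s_j}\,\rho(\sigma)^{-1}.
\]
The displacement of this map is bounded independently of $j$. So the bounded case applies to $(\kappa_j)$, and the image of $\kappa_j$ in $H$ tends to the identity.

We apply Lemma~\ref{lie} to the action of $H$ on $\R$. If its kernel is open, then for $j$ large $\rho(\gamma^{(j)})$ commutes with the images of a finite generating set of $\Gamma$. So $\rho(\gamma^{(j)})=\Id$, which contradicts $|s_j|\to\infty$. Otherwise, in a suitable coordinate, $\rho(\Gamma)$ is a non-abelian affine group. It contains a translation by some $c\neq0$ and, for a suitable origin, a map $t\mapsto\lambda t$ with $\lambda\neq1$. Write $\rho(\gamma^{(j)})t=p_jt+q_j$. Its commutators with these two maps are the translations by $(p_j-1)c$ and $(1-\lambda)q_j$, and both tend to the identity. So $\rho(\gamma^{(j)})\to\Id$, again a contradiction.

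We have shown that $\rho$ factors through a continuous homomorphism defined on the projection of $\Gamma$ to $G_1$. This projection is dense and $\Homeo^+(X)$ is Polish, so the homomorphism extends continuously to $G_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\rho$ is not conjugate to an action by translations, Lemma~\ref{centralizer} shows that $Z$ is cyclic and that Proposition~\ref{extend} applies to the action on $X/Z$.
\end{proof}

Actions by translations are controlled by the following result of Shalom \cite{Sha00}.

\begin{theorem}[Shalom]\label{shalom}
If $\Gamma<G$ is an irreducible cocompact lattice, then every homomorphism $\Gamma\to\R$ extends to a continuous homomorphism $G\to\R$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{order}]
We start with the second statement. By Theorem~\ref{shalom}, $\Gamma$ has no non-trivial homomorphism to $\R$. So an action without global fixed point is semiconjugate to a minimal action $\rho$, which is not conjugate to an action by translations. If its centralizer $Z$ is trivial, we conclude by Theorem~\ref{main}.

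Otherwise $Z$ is infinite cyclic, and the action on the circle $\R/Z$ extends continuously through one factor, say $G_1$. Let $\widetilde G_1$ be the group of pairs $(h,f)$, where $h\in G_1$ and $f\in\Homeo^+(\R)$ lifts the action of $h$. It is a compactly generated, locally compact central extension of $G_1$ by $Z$, and it acts continuously on $\R$. The preimage of $\Gamma$ in $\widetilde G_1\times G_2\times\dots\times G_n$ is an irreducible cocompact lattice. It is the direct product of $Z$ and of the copy of $\Gamma$ defined by $\rho$.

By Theorem~\ref{shalom}, the projection of this lattice onto $Z\simeq\Z$ extends to a continuous homomorphism with values in $\R$. By hypothesis, the extension vanishes on $G_2,\dots,G_n$. So it is a homomorphism $\psi\colon\widetilde G_1\to\R$. By density, $\psi$ takes integer values. It maps $Z$ isomorphically onto $\Z$ and vanishes on the elements $(\gamma_1,\rho(\gamma))$. Hence its kernel is an open subgroup that projects isomorphically onto $G_1$. This gives a continuous action of $G_1$ on $\R$ that extends $\rho$.

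Let us prove the first statement. A non-trivial continuous action of $G_i$ is non-trivial on the dense projection of $\Gamma$, so $\Gamma$ has a non-trivial left-orderable quotient. Conversely, assume that $\Gamma$ has such a quotient. Then it acts non-trivially on the line, and it has no global fixed point in a component of the complement of its fixed set. If $G$ has a non-trivial continuous homomorphism to $\R$, then some factor acts non-trivially by translations. If not, the second statement applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{circle}]
Suppose that a finite index subgroup $\Delta$ acts on the circle with infinite image. If there is a finite orbit, we replace $\Delta$ by the stabilizer of one of its points and restrict the action to a component of the complement of the fixed set. In all cases, $\Delta$ acts on $X$ without finite orbit, where $X$ is the line or the circle.

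The closures $H_i$ of the projections of $\Delta$ are open subgroups of finite index in the $G_i$, and $\Delta$ is an irreducible cocompact lattice in their product. By Theorem~\ref{shalom} and the hypothesis, $\Delta$ has no infinite abelian quotient. So it has a minimal action that is not conjugate to an action by translations. By Theorem~\ref{main} and Lemma~\ref{centralizer}, some $H_i$ has a continuous minimal action with trivial centralizer.

By Lemma~\ref{lie}, the group $H_i$ has an infinite discrete quotient, or it maps onto $\PSL_2(\R)$, or it maps onto a non-abelian affine group. In the last case, the logarithm of the slope is a non-trivial continuous homomorphism to $\R$. All three cases are excluded.
\end{proof}

\section{Trees, simple groups and commensurators}\label{examples}

\begin{proof}[Proof of Corollary~\ref{trees}]
Let $G_i$ be the closure of the projection of $\Gamma$ to $\Aut(T_i)$. It acts properly and cocompactly on $T_i$, so it is compactly generated. The group $\Gamma$ is an irreducible cocompact lattice in $G_1\times\dots\times G_n$.

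(1) Assume that $\Gamma$ has a non-trivial left-orderable quotient. By Theorem~\ref{order}, some $G_i$ has a non-trivial continuous action on the line. After a barycentric subdivision, $G_i$ acts on $T_i$ without inversion. The subgroup $N$ generated by the vertex stabilizers is open and normal, and $G_i/N$ is free by Bass--Serre theory \cite{Ser80}. Vertex stabilizers are compact, so $N$ acts trivially on the line and $G_i/N$ is not trivial. By density, $\Gamma$ maps onto $G_i/N$, hence onto $\Z$. The converse is clear.

(2) Let $N$ be an open normal subgroup of $G_i$. We check that it has finite index. Since $G_i$ is not discrete, some element of $N$ fixes a vertex $v$ and moves one of its neighbors. By local primitivity, the stabilizer of $v$ in $N$ is transitive on the neighbors of $v$. The group $G_i$ is transitive on the vertices at even distance from $v$, so the same holds at all these vertices. Hence $N$ is transitive on the vertices at odd distance from $v$. Thus $N$ is cocompact and open, and it has finite index.

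An open normal subgroup of an open subgroup of finite index has finitely many conjugates in $G_i$. Their intersection is open and normal in $G_i$, so it has finite index too. Moreover, a continuous homomorphism from a totally disconnected locally compact group to a Lie group has open kernel. So the hypotheses of Theorem~\ref{circle} hold. A left-orderable subgroup of finite index would be infinite and would act faithfully on the circle, so there is none.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{simple}]
Assume first that $\Gamma$ is a cocompact lattice in a product of two non-compact groups. The closures $G_1$ and $G_2$ of its projections are not compact, and $\Gamma$ is an irreducible cocompact lattice in $G_1\times G_2$.

Suppose that $\Gamma$ acts non-trivially on the line or on the circle. By simplicity, a finite orbit is a fixed point, so $\Gamma$ acts on one of these two spaces without finite orbit. Since $\Gamma$ has no non-trivial abelian quotient, Theorem~\ref{main} and Lemma~\ref{centralizer} provide a minimal action with trivial centralizer that extends continuously through a factor, say $G_1$. This action is faithful on $\Gamma$.

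Let $N$ be its kernel in $G_1$. If $N$ is open, then $\Gamma\cap(N\times G_2)$ is cocompact in the non-compact group $N\times G_2$. So it is infinite, and yet it acts trivially, which is impossible. If $N$ is not open, then $\Gamma$ is linear by Lemma~\ref{lie}. It is then residually finite by Malcev's theorem, which is impossible as well.

Assume now that $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex. By the rank rigidity theorem of Caprace and Sageev \cite{CS11}, there is an invariant convex subcomplex $V$ such that either some element of $\Gamma$ is a rank one isometry of $V$, or $V$ is a product of two unbounded cube complexes. In the first case, $\Gamma$ is virtually cyclic or acylindrically hyperbolic \cite{Sis18}, so it is not simple \cite{DGO17}. In the second case, $\Gamma$ permutes the finitely many irreducible factors of $V$ \cite{CS11}, and it preserves each of them by simplicity. So $\Gamma$ is a cocompact lattice in $\Aut(V_1)\times\Aut(V_2)$ for a decomposition $V=V_1\times V_2$ with unbounded factors. Both groups are non-compact, and the first part of the proof applies.
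\end{proof}

\begin{proof}[Proof of Corollary~\ref{comm}]
Let $C$ be the closure of the image of $\Gamma$ in $\Sym(\Gamma/\Lambda)$, and let $U<C$ be the stabilizer of the trivial coset. Since $\Lambda$ is commensurated, $U$ is compact and open. Since $\Gamma$ is finitely generated, $C$ is compactly generated. Embed $\Gamma$ diagonally in $H\times C$. Then $\Gamma\cap(H\times U)=\Lambda$ and $\Gamma\,(H\times U)=H\times C$. So $\Gamma$ is an irreducible cocompact lattice in $H\times C$.

By Proposition~\ref{extend}, the action extends continuously through $H$ or through $C$. In the second case, the compact group $U$ acts trivially on the line, and so does $\Lambda$. This is excluded.
\end{proof}

\end{document}
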